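\documentclass[onecolumn,11pt]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Bound States and the Excess Charge. Moving nuclei and large molecules.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how many electrons can be bound by $M$ nuclei of total charge $Z$, either below the continuous spectrum or exactly at its bottom. We prove that $N\le Z+CM$ with a universal constant $C$, for arbitrary nuclear charges and for all nuclear masses not smaller than the electron mass. This is the ionization conjecture without the approximation of clamped nuclei. For clamped nuclei we replace $M$ by the electrostatic capacity of the union of unit balls around the nuclei, and we show that the capacity gives the correct order in every region of space. In particular, a body of diameter $D$ holds at most $C(1+D)$ extra electrons, whatever its composition. We also bound the ionization energy of all neutral and negative molecules by a universal constant. The proofs use a multiplier that depends on the positions of all particles, and they need no Thomas--Fermi theory.
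\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Consider the Hamiltonian of $N$ electrons and $M$ nuclei of total charge $Z$. When $Z$ is lowered, the ground state energy reaches the continuous spectrum at a critical value $Z_{cr}$. Gridnev \cite{gridnev} showed that, under suitable conditions, a repulsive tail between the decay products keeps the ground state square integrable at this point. He thereby extended the two--electron theorem of \cite{hos} to finite and unequal masses. Many--electron atoms were treated later in \cite{gridnev2,bfls}. These results describe a system on its stability border, but they do not locate the border. Our aim is to locate it, in the same generality: finite masses, fermions, and states that may lie exactly at threshold.

An atom is bound if $N<Z+1$ \cite{zhislin}, and it is not bound if $N$ is large \cite{ruskai,sigal}. The ionization conjecture \cite{simon} asserts that the excess charge $N-Z$ of a bound atom is less than a universal constant. For clamped nuclei Lieb \cite{lieb} proved $N<2Z+M$. For atoms the main improvements were $N\le Z+o(Z)$ \cite{lsst}, $N\le Z+O(Z^{5/7})$ \cite{fs,sss} and $N<1.22Z+3Z^{1/3}$ \cite{nam}. Solovej \cite{solovej} proved the conjecture in Hartree--Fock theory. A recent preprint of OpenAI \cite{openai} states that $M$ clamped nuclei with charges at least one strictly bind at most $Z+CM$ electrons. It also gives universal upper and lower bounds on the ionization energy and the radius of neutral atoms. For moving nuclei, the bounds on $N-Z$ known to us grow with $Z$; see \cite{lieb,ruskai2}.

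Theorem~\ref{th:main} goes beyond the results stated in \cite{openai} in three directions. First, the nuclei may be quantum particles. This is not a small perturbation, because the recoil energy need not be small compared with the binding energy of the last electron. Second, the bound $CM$ is replaced by a capacity, which for a compact piece of matter is of order $M^{1/3}$. Third, the upper bound on the ionization energy holds for all molecules, uniformly in $M$. No result of \cite{openai} is used below.

The physical picture behind the proof is that of a grounded conductor. Lieb \cite{lieb}, developing an idea of Benguria, removes the electron $i$ with the weight $|x_i|$. This ignores screening and costs a factor of two. We remove each electron with a weight equal to the charge that would be induced on it if the electron cloud were a grounded, slightly transparent conductor. These weights depend on all particles. The main technical point is that this dependence costs no more kinetic energy than an ordinary localization. The Pauli principle then pays for all errors where the cloud is dense. What remains is the induced charge itself, and it is bounded by a capacity.

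Sec.~\ref{sec:2} contains the main theorem and two variational inequalities. The induced charge is constructed in Sec.~\ref{sec:3} and is used to remove an electron in Sec.~\ref{sec:4}. In Sec.~\ref{sec:5} we control the distant electrons and finish the proof. Sec.~\ref{sec:6} treats the critical charge and the optimality of the capacity bound, and Sec.~\ref{sec:7} lists what is left open.

\section{Bound States and the Excess Charge}\label{sec:2}

In units where the electron has mass $1/2$ and charge $-1$, the Hamiltonian is
\begin{equation}
H_N=-\sum_{i=1}^N\Delta_{x_i}-\sum_{k=1}^M\frac{\Delta_{R_k}}{m_k}
-\sum_{i,k}\frac{z_k}{|x_i-R_k|}+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac{z_kz_l}{|R_k-R_l|},
\end{equation}
with $x_i,R_k\in\R^3$ and $N,M\ge1$. We put $Z=\sum_kz_k$ and $E_N=\inf\sigma(H_N)$, and we impose two requirements.
\begin{itemize}
\item[R1] $z_k>0$ and $1\le m_k\le\infty$. If $m_k=\infty$, the nucleus is \emph{clamped}, that is, $R_k$ is a parameter. The electrons are fermions with two spin states. Identical nuclei may obey any statistics.
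\item[R2] $E_N$ is an eigenvalue, with a normalized eigenfunction $\Psi$. If no nucleus is clamped, this refers to the operator with the center of mass removed.
\end{itemize}
The ionization energy $I=E_{N-1}-E_N$ is always nonnegative. R2 allows $I=0$, and more generally any ground state at threshold. We write $\langle G\rangle=\int G|\Psi|^2$, with spins summed. In the main text $\Psi$ is treated as an eigenfunction of $H_N$ itself. The Appendix explains the change needed when the center of mass is free.

Let $K\subset\R^3$ be a compact union of closed unit balls. Its equilibrium potential $h$ is the Coulomb potential of a positive measure on $K$. It satisfies $0<h\le1$, and $h=1$ on $K$. The total mass of the measure is the capacity $\Capa K$, and $\int|\nabla h|^2=4\pi\Capa K$ \cite{liebloss}. A ball of radius $r$ has capacity $r$. The letters $C,c$ denote positive universal constants.

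\begin{theorem}\label{th:main}
Suppose that R1--2 hold, and let $D=\max_{k,l}|R_k-R_l|$. Then:

(a) $N\le Z+C\min\{M,\;1+\langle D\rangle\}$.

(b) If all nuclei are clamped, then $N\le Z+C\Capa K$, where $K$ is the union of the closed unit balls centered at the nuclei.

(c) If $N\ge Z$, then $E_{N-1}-E_N\le C$.
\end{theorem}

\underline{\emph{Remark 1:}} For $M$ nuclei with bounded spacing, $\Capa K$ is at most of order $M^{1/3}$ if they fill a cube, and at most of order $M/\log M$ if they form a straight chain. Theorem~\ref{th:sharp} shows that (b) is optimal up to the value of $C$.

\underline{\emph{Remark 2:}} Part (a) is false for bosonic electrons \cite{bl}. In our proof the antisymmetry produces a gain only once, in (\ref{pauli}).

For a function $f$ of the particle positions we write
\[
|\nabla f|^2=\sum_i|\nabla_{x_i}f|^2+\sum_km_k^{-1}|\nabla_{R_k}f|^2 .
\]
We call $f$ \emph{$C$-Lipschitz} if it changes by at most $C\delta$ when every moving particle is displaced by at most $\delta$. Since $m_k\ge1$, this implies $|\nabla f|\le C$ almost everywhere, whatever the number of particles. All multipliers below are invariant under the exchange of identical nuclei. Finally, let
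\[
\phi_i(y)=\sum_k\frac{z_k}{|y-R_k|}-\sum_{j\ne i}\frac1{|y-x_j|}.
\]

\begin{lemma}\label{lem:var}
Let $f$ be real, bounded, Lipschitz, and symmetric in the electrons other than $i$. Then:

(a) $\langle f^2\phi_i(x_i)\rangle\ge I\langle f^2\rangle+\|\nabla_{x_i}(f\Psi)\|^2-\langle|\nabla f|^2\rangle$.

(b) Suppose that $f$ vanishes whenever a nucleus, or an electron other than $i$, lies in a fixed open ball $B(y,s)$. Then
\[
\bigl\langle f^2[\phi_i(y)-\phi_i(x_i)]\bigr\rangle\le\pi^2s^{-2}\langle f^2\rangle+\langle|\nabla f|^2\rangle .
\]
\end{lemma}

\begin{proof}
We multiply the Schr\"odinger equation by $f^2\overline\Psi$ and integrate. In the sense of forms this gives
\begin{equation}\label{ims}
\langle|\nabla f|^2\rangle=\bigl(f\Psi,(H_{N-1}-E_N)f\Psi\bigr)+\|\nabla_{x_i}(f\Psi)\|^2-\langle f^2\phi_i(x_i)\rangle ,
\end{equation}
where $H_{N-1}$ acts on all particles except the electron $i$. Once the position and spin of that electron are fixed, $f\Psi$ is an admissible state for $H_{N-1}$. This proves (a).

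For (b), add to this state an electron in the Dirichlet ground state of $B(y,s)$, and antisymmetrize. The resulting terms have disjoint supports. By Newton's theorem the added electron has energy $\pi^2s^{-2}-\phi_i(y)$. Since $H_N\ge E_N$, the first term on the right of (\ref{ims}) is at least $\langle f^2[\phi_i(y)-\pi^2s^{-2}]\rangle$.
\end{proof}

\section{The Induced Charge}\label{sec:3}

This section concerns configurations of point particles and does not involve $\Psi$. We fix a number $L\ge1$ and a function $b$ on $\R^3$, which may depend on the nuclei. It will be chosen later, subject to the following requirement.
\begin{itemize}
\item[R3] $1\le b\le L$, $b(R_k)=1$ for all $k$, and $|b(y)-b(y')|\le|y-y'|$. For fixed $y$, $b(y)$ is a $C$-Lipschitz function of the nuclei.
\end{itemize}
No constant $C$ will depend on $L$.

Let $\nu=\sum_kz_k\delta_{R_k}+\sum_j\delta_{x_j}$, and let $0<\varepsilon<1$ be a constant to be fixed in Theorem~\ref{th:u}. In the manner of the stopping--time decompositions of \cite{fefferman}, we define the local length
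\begin{equation}
\ell(y)=\min\Bigl\{b(y),\ \sup\bigl\{r>0:\ \nu(B(y,r))\le1+\varepsilon/r\bigr\}\Bigr\}.
\end{equation}
If $y$ or the particles are displaced by at most $\delta$, the supremum changes by at most $\delta$. Hence $|\ell(y)-\ell(y')|\le|y-y'|$, and $\ell(y)$ is $C$-Lipschitz in the particles. Moreover $\varepsilon/(N+Z)\le\ell\le L$. With $\ell=\ell(y)$ we have
\begin{equation}\label{stop}
\nu(B(y,\ell))\le1+\varepsilon/\ell\ \text{ always},\qquad
\nu(\overline B(y,\ell))\ge1+\varepsilon/\ell\ \text{ if }\ell<b(y).
\end{equation}

A \emph{cell} is a pair $\alpha=(s,y)$ with $s\in2^{\mathbb Z}$ and $y\in s\mathbb Z^3$. Let $Q_\alpha$ be the half--open cube of side $s$ centered at $y$, and let $B_\alpha=B(y,3s)$. We denote by $n_\alpha$ and $n_\alpha^*$ the numbers of electrons in $Q_\alpha$ and in $B_\alpha$. The cell is \emph{active} if $10s\le\ell(y)\le50s$. In that case
\begin{equation}\label{active}
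7s\le\ell\le53s\ \text{ on }B_\alpha,\qquad \nu(B_\alpha)\le1+\varepsilon/s .
\end{equation}
Therefore each point lies in at most $C$ active balls $B_\alpha$.

We fix smooth functions $\chi,\eta$ with values in $[0,1]$. The first equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The second equals $1$ on $[19,41]$ and is supported in $(10,50)$. We also fix a radial probability density $\omega$ that is positive exactly on the open unit ball and has a smooth square root, and we write $\omega_s=s^{-3}\omega(\cdot/s)$. Put
\begin{gather}
\chi_\alpha(x)=\chi(|x-y|/s),\qquad \eta_\alpha=\eta(\ell(y)/s),\qquad \kappa_\alpha=s\min\{s,\varepsilon\},\\
\tau_\alpha(x)=\kappa_\alpha\eta_\alpha^2\sum_i\chi_\alpha(x_i)^2\,\omega_s(x-x_i).
\end{gather}
The function $\tau_\alpha$ is supported in $\overline B_\alpha$, and it vanishes unless $\alpha$ is active. By (\ref{active}),
\begin{equation}\label{tau}
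0\le\tau_\alpha\le C\varepsilon s^{-2}.
\end{equation}
The \emph{home cell} $\alpha(j)$ of the electron $j$ is determined by $20s\le\ell(x_j)<40s$ and $x_j\in Q_\alpha$. For this cell $\eta_\alpha=\chi_\alpha(x_j)=1$.

For any function $v$, let $v_\alpha$ denote its mean value over $B_\alpha$. The potential $u$ of our conductor and the induced charge $\sigma$ are defined by
\begin{equation}\label{u}
u=1-\sigma*|x|^{-1},\qquad \sigma=\sum_\alpha u_\alpha\tau_\alpha .
\end{equation}

\begin{theorem}\label{th:u}
There is a universal $\varepsilon>0$ such that (\ref{u}) has a unique solution for every configuration. It satisfies
\begin{equation}\label{harnack}
0<u\le1,\qquad \ell\,|\nabla_xu|\le8u .
\end{equation}
The functions $f_{\alpha i}=\sqrt{\kappa_\alpha u_\alpha}\,\eta_\alpha\chi_\alpha(x_i)$ of the configuration are bounded and Lipschitz, and almost everywhere
\begin{equation}\label{fisher}
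\sum_{\alpha,i}|\nabla f_{\alpha i}|^2\le CA,\qquad\text{where}\quad A=\sum_ju(x_j).
\end{equation}
\end{theorem}

By (\ref{active}) and (\ref{harnack}), $u$ varies by a factor of at most $e^7$ on an active ball. In particular,
\begin{equation}\label{count}
\sum_{\alpha\ \mathrm{active}}u_\alpha n_\alpha^*\le CA .
\end{equation}

\begin{proof}
Only finitely many $\tau_\alpha$ are nonzero, locally uniformly in the configuration. Thus (\ref{u}) is a finite linear system for the numbers $u_\alpha$. Replace $\tau_\alpha$ by $\theta\tau_\alpha$, and call $\theta\in[0,1]$ \emph{good} if there is a solution satisfying (\ref{harnack}). Clearly $\theta=0$ is good.

The set of good $\theta$ is closed. Indeed, the numbers $u_\alpha\in[0,1]$ converge along a subsequence. The limiting function is nonnegative, obeys the gradient bound and tends to $1$ at infinity. By Gronwall's inequality it is positive.

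To see that the set is open, let $\theta$ be good, fix $x$, and put $r=\ell(x)/2$. By (\ref{active}), (\ref{tau}) and (\ref{harnack}),
\[
0\le\Delta u\le C\varepsilon r^{-2}u(x)\qquad\text{on }B(x,r).
\]
On this ball write $u=U-\gamma$, where $U$ is harmonic and $\gamma\ge0$ vanishes on the boundary. The Green's function of the ball gives $\gamma(x)+r|\nabla_x\gamma(x)|\le C\varepsilon u(x)$. Since $U$ is positive, $|\nabla_xU(x)|\le3U(x)/r$. Therefore
\[
\ell|\nabla_xu|\le(6+C\varepsilon)u\le7u
\]
if $\varepsilon$ is small. Lemma~\ref{lem:lin} below, with $k_\alpha=0$, shows that the homogeneous system has only the zero solution. So the solution is unique, and $u$ and $\nabla_xu$ depend continuously on $\theta$ in the supremum norm. Because $\inf u>0$ and $\ell\le L$, all nearby values of $\theta$ are good. Hence $\theta=1$ is good.

The linear system is nonsingular, and its coefficients are locally Lipschitz in the configuration. The same is then true of the numbers $u_\alpha$. Write
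\[
\tau_\alpha=\sum_ip_{\alpha i}^2,\qquad p_{\alpha i}(x)=\sqrt{\kappa_\alpha}\,\eta_\alpha\chi_\alpha(x_i)\sqrt{\omega_s(x-x_i)} .
\]
Let $\partial$ be the derivative with respect to one coordinate of one particle. By the Schwarz inequality, $\partial\tau_\alpha=\sqrt{\tau_\alpha}\,k_\alpha$ with $k_\alpha^2\le4\sum_i(\partial p_{\alpha i})^2$. The balls $B_\alpha$ do not move, so $v=\partial u$ solves (\ref{lin}). We apply Lemma~\ref{lem:lin} and sum over the coordinates, with the weight $m_k^{-1}$ for the nucleus $k$. Since $\|\tau_\alpha\|_1u_\alpha=\sum_if_{\alpha i}^2$, the result is
\begin{equation}\label{fisher2}
\sum_{\alpha,i}f_{\alpha i}^2\,|\nabla\log u_\alpha|^2
\le C\sum_{\alpha,i}u_\alpha\int|\nabla p_{\alpha i}|^2dx
\le C\sum_{\alpha\ \mathrm{active}}u_\alpha\kappa_\alpha s^{-2}n_\alpha^* .
\end{equation}
In the last step we used $|\nabla\eta_\alpha|\le C/s$. The terms of $\sum|\nabla f_{\alpha i}|^2$ in which the gradient falls on $\eta_\alpha\chi_\alpha(x_i)$ obey the same bound. Now $\kappa_\alpha\le s^2$ and (\ref{count}) give (\ref{fisher}). Finally, $f_{\alpha i}\le s$ and $A\le N$, so each $f_{\alpha i}$ is bounded and globally Lipschitz.
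\end{proof}

The lemma used in this proof is an analogue of the fact that Fisher information decreases under a Markov map.

\begin{lemma}\label{lem:lin}
Let $\varepsilon$ be small enough, and let $u$ satisfy (\ref{u}) and (\ref{harnack}). Suppose that the functions $k_\alpha$ are bounded and that
\begin{equation}\label{lin}
v=-\sum_\alpha\bigl(v_\alpha\tau_\alpha+u_\alpha\sqrt{\tau_\alpha}\,k_\alpha\bigr)*|x|^{-1}.
\end{equation}
Then
\[
\int u\,|\nabla_x(v/u)|^2+\sum_\alpha u_\alpha\|\tau_\alpha\|_1(v_\alpha/u_\alpha)^2\le C\sum_\alpha u_\alpha\|k_\alpha\|_2^2 .
\]
The same holds with $\theta\tau_\alpha$ in place of $\tau_\alpha$, for $0\le\theta\le1$.
\end{lemma}

\begin{proof}
Put $\xi=v/u$ and $\bar\xi_\alpha=v_\alpha/u_\alpha$. At infinity $\xi=O(|x|^{-1})$ and $\nabla_x\xi=O(|x|^{-2})$, so integration by parts gives
\[
-\int\xi\,\Delta v=\int u|\nabla_x\xi|^2-\frac12\int\xi^2\Delta u .
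\]
We insert (\ref{u}) and (\ref{lin}) and complete the square:
\begin{equation}\label{energy}
\int u|\nabla_x\xi|^2+2\pi Y=2\pi X-4\pi\sum_\alpha u_\alpha\int\sqrt{\tau_\alpha}\,k_\alpha\xi ,
\end{equation}
where
\[
X=\sum_\alpha u_\alpha\int\tau_\alpha(\xi-\bar\xi_\alpha)^2,\qquad Y=\sum_\alpha u_\alpha\|\tau_\alpha\|_1\bar\xi_\alpha^{\,2}.
\]
The number $\bar\xi_\alpha$ is the mean of $\xi$ over $B_\alpha$ with the weight $u$, and this weight is comparable to a constant on an active ball. The Poincar\'e inequality, (\ref{tau}) and the bounded overlap of active balls therefore yield $X\le C\varepsilon\int u|\nabla_x\xi|^2$. The last term in (\ref{energy}) is at most
\[
4\pi\Bigl(\sum_\alpha u_\alpha\|k_\alpha\|_2^2\Bigr)^{1/2}\bigl(X^{1/2}+Y^{1/2}\bigr).
\]
For small $\varepsilon$ the terms containing $X$ and $Y$ are absorbed on the left. Only the upper bound (\ref{tau}) was used, so the proof also covers $\theta\tau_\alpha$.
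\end{proof}

From now on $\varepsilon$ is fixed, and constants may depend on it.

\section{Removal of One Electron}\label{sec:sec4}\label{sec:4}

Denote the total induced charge by $F=\int\sigma=\sum_{\alpha,i}f_{\alpha i}^2$. It satisfies $0<F\le CLN$.

\begin{theorem}\label{th:removal}
There is a universal $r_0\in(0,1/16]$ such that R1--3 imply
\begin{equation}\label{key}
Z-N\ \ge\ I\langle F\rangle-C\langle A'\rangle,\qquad\text{where}\quad A'=\sum_{j:\ \ell(x_j)>r_0}u(x_j).
\end{equation}
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:var}(a) to each $f=f_{\alpha i}$ and sum over $\alpha$ and $i$. The sums converge absolutely, by (\ref{fisher}) and the boundedness of $F$.

We begin with the potential energy. Let $\Phi=\sum_kz_k|\cdot-R_k|^{-1}-\sum_j|\cdot-x_j|^{-1}$ be the potential of all particles. By Newton's theorem, $\omega_s*|x|^{-1}$ lies between $0$ and $\min\{|x|^{-1},C/s\}$, and it equals $|x|^{-1}$ for $|x|\ge s$. Consequently, where $f_{\alpha i}\ne0$,
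\begin{equation}\label{smear}
\phi_i(x_i)\le(\omega_s*\Phi)(x_i)+\frac Cs+\sum_{k:\,R_k\in B_\alpha}\frac{z_k}{|x_i-R_k|}.
\end{equation}
If an active ball contains a nucleus, then $7s\le\ell(R_k)\le b(R_k)=1$. By (\ref{active}) the nuclear charge in that ball is then at most $2/s$. We use the inequality $\int|\psi|^2/|x-R|\le\|\psi\|\,\|\nabla\psi\|$ in the variable $x_i$. It shows that the last term of (\ref{smear}) contributes at most
\[
\tfrac12\|\nabla_{x_i}(f_{\alpha i}\Psi)\|^2+2s^{-2}\langle f_{\alpha i}^2\rangle .
\]
Since $\kappa_\alpha(s^{-1}+s^{-2})\le2$, the bound (\ref{count}) gives $\sum f_{\alpha i}^2(s^{-1}+s^{-2})\le CA$. The first term of (\ref{smear}) can be summed exactly. With $P=\sum_kz_ku(R_k)$, Eq.~(\ref{u}) gives
\begin{equation}
\sum_{\alpha,i}f_{\alpha i}^2(\omega_s*\Phi)(x_i)=\int\Phi\,\sigma
=\sum_kz_k[1-u(R_k)]-\sum_j[1-u(x_j)]=Z-N-P+A .
\end{equation}

Next we turn to the kinetic energy. For $x_i\in Q_\alpha$ we have $f_{\alpha i}=g_\alpha$, where $g_\alpha=\eta_\alpha\sqrt{\kappa_\alpha u_\alpha}$ is symmetric in all electrons. Divide the configuration space according to which electrons lie in $Q_\alpha$. On each part $g_\alpha\Psi$ is antisymmetric in those electrons. The sum of the lowest $n$ Neumann eigenvalues of $Q_\alpha$, counted with spin, is at least $cs^{-2}(n-2)_+^{5/3}$. This yields the local exclusion bound of Dyson and Lenard \cite{dl},
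\begin{equation}\label{pauli}
\sum_i\|\nabla_{x_i}(f_{\alpha i}\Psi)\|^2\ge cs^{-2}\bigl\langle g_\alpha^2\,(n_\alpha-2)_+^{5/3}\bigr\rangle .
\end{equation}
Let $r_0\le\min\{\varepsilon,1/16\}$, and let $\mathcal S$ be the set of home cells of the electrons with $\ell(x_j)\le r_0$. For $\alpha\in\mathcal S$ we have $s\le r_0/20$ and $g_\alpha^2=s^2u_\alpha$. Collecting these bounds and using (\ref{fisher}), we obtain
\begin{equation}\label{star}
Z-N\ge\bigl\langle IF+P+c_1T-C_1A\bigr\rangle,\qquad T=\sum_{\alpha\in\mathcal S}u_\alpha(n_\alpha-2)_+^{5/3},
\end{equation}
where $c_1,C_1$ do not depend on $r_0$.

It remains to estimate $A$ for a fixed configuration. For every $\delta>0$ there is $C_\delta$ such that $n\le\delta(n-2)_+^{5/3}+C_\delta$ for all $n\ge0$. Hence
\[
A-A'\le C\sum_{\alpha\in\mathcal S}u_\alpha n_\alpha\le C\delta\,T+C_\delta\sum_{\alpha\in\mathcal S}u_\alpha .
\]
The center of a cell $\alpha=(s,y)\in\mathcal S$ satisfies $\ell(y)\le41s<1$. By Lemma~\ref{lem:local} below,
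\[
u_\alpha\le Cs\int_{B(y,205s)}u\,d\nu .
\]
For each $s$ these balls have bounded overlap, and the dyadic numbers $s\le r_0$ add up to at most $2r_0$. Therefore $\sum_{\alpha\in\mathcal S}u_\alpha\le Cr_0\int u\,d\nu=Cr_0(P+A)$, and
\[
A\le A'+C\delta\,T+C_\delta r_0(P+A).
\]
Choosing first $\delta$ and then $r_0$ small, we get $C_1A\le2C_1A'+c_1T+P$. Together with (\ref{star}) this proves (\ref{key}).
\end{proof}

\begin{lemma}\label{lem:local}
If $r=\ell(y)<1$, then $u(y)\le Cr\int_{B(y,5r)}u\,d\nu$.
\end{lemma}

\begin{proof}
On $B(y,2r)$ write $u=U-\gamma$, with $U$ harmonic and $\gamma\ge0$ vanishing on the boundary. By Harnack's inequality, $U\ge cU(y)\ge cu(y)$ on $\overline B(y,r)$.

The function $\gamma$ is at most the potential of those charges $u_\alpha\tau_\alpha$ whose balls meet $B(y,2r)$. For an active cell of this kind, (\ref{active}) gives $s\le3r/7$, so $B_\alpha\subset B(y,5r)$. Moreover $\tau_\alpha*|x|^{-1}\le C\kappa_\alpha n_\alpha^*/s\le Crn_\alpha^*$. As in (\ref{count}), it follows that
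\[
\gamma\le Cr\sum_{x_j\in B(y,5r)}u(x_j).
\]
We have shown that $cu(y)\le u(x)+Cr\int_{B(y,5r)}u\,d\nu$ for every $x\in\overline B(y,r)$. Average this over $x$ with respect to $\nu$. Since $r<b(y)$, Eq.~(\ref{stop}) gives $\nu(\overline B(y,r))\ge\varepsilon/r$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(c)]
Take $b\equiv1$. If $\ell(x_j)>r_0$, then $f_{\alpha(j)j}^2\ge cu(x_j)$. Thus $A'\le CF$, and (\ref{key}) becomes
\begin{equation}\label{partc}
Z-N\ge(I-C)\langle F\rangle .
\end{equation}
Since $\langle F\rangle>0$, the condition $N\ge Z$ forces $I\le C$.
\end{proof}

\section{Electrons Far from the Nuclei}\label{sec:sec5}\label{sec:5}

To bound $A'$ we enclose the nuclei in a set $K$, which is a union of closed unit balls. Let $h$ be its equilibrium potential, and let $t(x)=\dist(x,K)$. The three bounds in Theorem~\ref{th:main}(a),(b) correspond to three choices of $K$, of a larger set $\widehat K$, of a weight $\Theta$ and of a number $\Gamma$.
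\begin{itemize}
\item[(i)] $K=\bigcup_k\overline B(R_k,1)$, $\ \widehat K=\{t\le1\}$, $\ \Theta=1$, $\ \Gamma=M$.
\item[(ii)] $K=\overline B(\bar R,\rho)$ with $\bar R=M^{-1}\sum_kR_k$ and $\rho=1+\max_k|R_k-\bar R|$, $\ \widehat K=\{h\ge1/2\}$, $\ \Theta=1-h$, $\ \Gamma=1+D$.
\item[(iii)] All nuclei are clamped, $K=\bigcup_k\overline B(R_k,1)$, $\ \widehat K=\{h\ge1/2\}$, $\ \Theta=1-h$, $\ \Gamma=\Capa K$.
\end{itemize}
Put $\beta=1+\dist(\cdot,\widehat K)$. Comparison with the potential of a single unit ball gives $h\ge(1+t)^{-1}$. Hence $\widehat K\supset\{t\le1\}$ in all three cases, and
\begin{equation}\label{outside}
t>1,\qquad\beta\le t,\qquad\Theta\ge1/2\qquad\text{outside }\widehat K .
\end{equation}
The functions $t$ and $\beta$ are $C$-Lipschitz in the nuclei. Outside $K$ the gradient of $\Theta$, with respect to $x$ and to the moving nuclei, is at most $C\Theta/t$. In case (ii) this follows from $\Theta=t/(t+\rho)$. In case (iii) it is the gradient bound for nonnegative harmonic functions.

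Define
\begin{equation}
w=\Theta^2\,\frac{\min\{t,1\}^9}{1+t/L},
\end{equation}
and let $n_i'$ be the number of electrons other than $i$ within the distance $t(x_i)/16$ of $x_i$.

\begin{proof}[Proof of Theorem~\ref{th:main}(a),(b)]
The function $b=\min\{\beta,L\}$ satisfies R3. We split the electrons that occur in $A'$ into two groups.

Suppose first that $\ell(x_j)\ge r_0\beta(x_j)$. The home cell then has $c\beta(x_j)\le s\le\beta(x_j)/20$, so that $f_{\alpha(j)j}^2\ge c\beta(x_j)u(x_j)$. By Lemma~\ref{lem:geo}(a) below, $h\ge c/\beta(x_j)$ on $B(x_j,s)$. Therefore
\[
u(x_j)\le Cf_{\alpha(j)j}^2\,(\omega_s*h)(x_j),
\]
and the sum over this group is at most $C\int h\,\sigma$. The last integral equals the integral of $\sigma*|x|^{-1}=1-u\le1$ against the equilibrium measure of $K$. So the first group contributes at most $C\Capa K\le C\Gamma$.

Now suppose that $r_0<\ell(x_j)<r_0\beta(x_j)$. Then $\beta(x_j)>1$, so $x_j\notin\widehat K$. Assume also that $t(x_j)\le L$. By (\ref{outside}) we have $w(x_j)\ge1/8$, $\ell(x_j)<b(x_j)$ and $\ell(x_j)<t(x_j)/16$. By (\ref{stop}), the ball $\overline B(x_j,\ell(x_j))$ has $\nu$-measure greater than one. It contains no nucleus, so it contains a second electron. Thus $u(x_j)\le1\le8w(x_j)n_j'$.

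Altogether,
\[
A'\le C\Gamma+8\sum_jw(x_j)n_j'+\#\{j:\ t(x_j)>L\}.
\]
We insert this into (\ref{key}) and use $I\ge0$, Lemma~\ref{lem:crowd} and Lemma~\ref{lem:geo}(b):
\begin{equation}\label{final}
N-Z\le C\langle\Gamma\rangle+C\bigl\langle\#\{j:\ t(x_j)>L\}\bigr\rangle .
\end{equation}
As $L\to\infty$, the last term vanishes by dominated convergence.
\end{proof}

Two lemmas complete this proof. The first one says that distant electrons rarely come in pairs, because one member of a pair could be moved aside with a gain of energy.

\begin{lemma}\label{lem:crowd}
In each of the cases (i)--(iii),
\[
\Bigl\langle\sum_iw(x_i)n_i'\Bigr\rangle\le C\Bigl\langle\int_{\R^3\setminus K}\frac{\Theta^2}{(1+t)^4}\,dx\Bigr\rangle .
\]
\end{lemma}

\begin{proof}
Fix $i$, and abbreviate $r=t(x_i)/8$, $w_i=w(x_i)$ and $a(y)=\min\{r,\ \min_{j\ne i}|y-x_j|\}$. Choose a smooth function $\zeta$, supported in $[1,4]$, such that $\sum_{s\in2^{\mathbb Z}}\zeta(\lambda/s)^2=1$ for $\lambda>0$. For $y\in\R^3$ and $s\in2^{\mathbb Z}$ put
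\[
f_{y,s}=\sqrt{w_i\,r\,\omega_r(y-x_i)}\;\zeta(a(y)/s),
\]
and put $f_{y,s}=0$ where $r=0$. Where $f_{y,s}\ne0$ we have $s\le a(y)\le r$. The ball $B(y,s)$ then lies in $B(x_i,2r)$ and contains neither a nucleus nor an electron other than $i$. So Lemma~\ref{lem:var}(b) applies. We sum it over $s$ and integrate over $y$. This is legitimate because $w_ir\le L$.

On the left side the nuclei cancel by Newton's theorem, and we get the expectation of
\[
w_ir\sum_{j\ne i}\Bigl(\frac1{|x_i-x_j|}-(\omega_r*|x|^{-1})(x_i-x_j)\Bigr)\ \ge\ c\,w_in_i' .
\]
Here we used that every term in the sum is nonnegative, and is at least $c/r$ if $|x_i-x_j|\le r/2$.

On the right side, $|\nabla w_i|\le Cw_i/r$, while $r$ and $a(y)$ are $C$-Lipschitz. Hence
\[
\sum_s\bigl(\pi^2s^{-2}f_{y,s}^2+|\nabla f_{y,s}|^2\bigr)\le Cw_ir^{-2}a(y)^{-2}\,\mathbf 1_{\{|y-x_i|\le r\}} .
\]
Let $n_i''\ge1$ be the number of electrons in $B(x_i,2r)$. For any $\lambda\le r$, we separate the balls of radius $\lambda$ around the electrons and find
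\[
\int_{B(x_i,r)}a(y)^{-2}dy\le Cr^3\lambda^{-2}+Cn_i''\lambda .
\]
Take $\lambda=r(n_i'')^{-1/3}$ and sum over $i$. This gives
\begin{equation}\label{move}
\Bigl\langle\sum_iw_in_i'\Bigr\rangle\le C\Bigl\langle\sum_{i:\,x_i\notin K}w_i\,t(x_i)^{-1}(n_i'')^{2/3}\Bigr\rangle .
\end{equation}

For a fixed configuration, take a Whitney decomposition of $\R^3\setminus K$ into disjoint cubes $Q$, with $ct\le\operatorname{diam}Q\le t/16$ on $Q$. Let $n_Q$ be the number of electrons in $Q$, and let $t_Q,w_Q$ be the values of $t,w$ at its center. Then
\[
\sum_iw_in_i'\ge c\sum_Qw_Qn_Q(n_Q-1).
\]
The balls $B(x,t(x)/4)$ with $x\in Q$ meet at most $C$ cubes $Q'$, and $t,w$ are comparable to $t_Q,w_Q$ on all of them. Each $Q'$ arises in this way from at most $C$ cubes $Q$. Since $n_Qn_{Q'}^{2/3}\le n_Q^{5/3}+n_{Q'}^{5/3}$, the sum on the right of (\ref{move}) is at most $C\sum_Qw_Qt_Q^{-1}n_Q^{5/3}$.

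By Young's inequality, for every integer $n\ge0$,
\[
t^{-1}n^{5/3}\le\delta\,n(n-1)+C_\delta(t^{-1}+t^{-6}).
\]
For small $\delta$ the first term is absorbed by the left side of (\ref{move}), which is finite. The remainder is bounded by
\[
C\sum_Qw_Q(t_Q^{-1}+t_Q^{-6})\le C\int_{\R^3\setminus K}w\,(t^{-4}+t^{-9})\,dx\le C\int_{\R^3\setminus K}\Theta^2(1+t)^{-4}dx .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:geo}
In each of the cases (i)--(iii): (a) $h\ge c/\beta$; (b) $\int_{\R^3\setminus K}\Theta^2(1+t)^{-4}dx\le C\Gamma$.
\end{lemma}

\begin{proof}
(a) Let $x'$ be a point of $\widehat K$ nearest to $x$. If $t(x')\le2$, then $h\ge1/4$ on $B(x',1)$. Otherwise we are in case (ii) or (iii), $h$ is harmonic in $B(x',2)$, and $h(x')\ge1/2$. Harnack's inequality then gives $h\ge c$ on $B(x',1)$. In both situations the maximum principle yields $h(x)\ge c\min\{1,|x-x'|^{-1}\}\ge c/\beta(x)$.

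(b) In case (i) the integral is at most $\sum_k\int_{|x-R_k|>1}|x-R_k|^{-4}dx=4\pi M$.

In the other two cases, let $\mathcal C$ be the set of centers of the unit balls contained in $K$. Outside $K$ we have $1+t=\dist(\cdot,\mathcal C)$. If $p\in\mathcal C$, then $\Theta$ vanishes on $B(p,1)$. The Schwarz inequality along a ray from $p$ gives $\Theta(p+re)^2\le\int_1^r|\nabla\Theta(p+r'e)|^2r'^2dr'$ for $|e|=1$ and $r\ge1$. Thus, for $\lambda\ge1$,
\[
\int_{B(p,2\lambda)}\Theta^2\le C\lambda^3\int_{B(p,2\lambda)}|\nabla\Theta|^2 .
\]
Sum this over a maximal $\lambda$-separated subset of $\mathcal C$. The balls have bounded overlap and cover $\{1+t<\lambda\}$. So the integral of $\Theta^2$ over that set is at most $C\lambda^3\int|\nabla h|^2\le C\lambda^3\Capa K$. Now multiply by $\lambda^{-4}$, sum over $\lambda=2,4,8,\dots$, and use $\Capa K\le\Gamma$.
\end{proof}

\section{The Critical Charge and the Maximal Charge of a Body}\label{sec:6}

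Consider first an atom with any nuclear mass $m_1\ge1$. Let $Z_n\to Z_{cr}$ be a sequence of nuclear charges for which a ground state exists, as in the setting of \cite{gridnev}. Theorem~\ref{th:main}(a) gives
\[
Z_{cr}\ge N-C .
\]
The repulsive tail $(N-1-Z_{cr})/r$ between the last electron and the remaining ion is what produces the bound states at threshold in \cite{gridnev,gridnev2}. We see that its strength is bounded uniformly in $N$ and in the mass.

For extended systems, Theorem~\ref{th:main}(b) can be turned into a two--sided statement. Let $S\subset\R^3$ be a nonempty compact set, and let $S_1$ be its closed unit neighborhood. Denote by $q(S)$ the supremum of $N-Z$ over all systems satisfying R1--2 whose nuclei are clamped at points of $S$. The number and the charges of the nuclei are arbitrary.

\begin{theorem}\label{th:sharp}
$c\Capa S_1\le q(S)\le C\Capa S_1$.
\end{theorem}

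\begin{proof}
The upper bound follows from Theorem~\ref{th:main}(b), because $K\subset S_1$.

For the lower bound let $\Gamma=\Capa S_1$, and let $0<\delta<1$ be a small constant. Draw $M'=\lceil\delta\Gamma/6\rceil$ independent points from the normalized equilibrium measure of $S_1$. The expected inverse distance between two of them is $1/\Gamma$. Move each point by at most $1$ to a point $R_k\in S$. Then
\[
\mathbb E\sum_{l\ne k}\frac1{\max\{1,|R_k-R_l|\}}\le\frac{3(M'-1)}\Gamma\le\frac\delta2 .
\]
By Markov's inequality there is a draw in which this sum is at most $\delta$ for at least half of the indices $k$. Keep only these points. Their number is $M\ge\delta\Gamma/12$, their mutual distances are at least $1/\delta$, and $\sum_{l\ne k}|R_k-R_l|^{-1}\le\delta$ for each $k$.

Place a nucleus of charge $1/2$ at each point, and omit the constant nuclear repulsion. Recall that $-\Delta-1/(2|x|)$ has the ground state energy $-1/16$. At any $x$, all nuclei other than the nearest one produce a potential of at most $\delta$. We drop the electron repulsion and apply the IMS formula with the disjoint balls $B(R_k,1/(2\delta))$. This gives
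\[
E_n\ge-n(1/16+C\delta)\qquad\text{for all }n .
\]
On the other hand, put one electron into each ball, in a radially cut off hydrogenic orbital. By Newton's theorem,
\[
E_M\le-M(1/16-C\delta).
\]
For small $\delta$ it follows that $E_M<E_n$ whenever $n\le3M/4$. Hence $E_N<E_{N-1}$ for some $N>3M/4$, and $E_N$ is an eigenvalue by the HVZ theorem \cite{reed}. Since $Z=M/2$, we obtain $N-Z>M/4\ge\delta\Gamma/48$.
\end{proof}

\section{Conclusions}\label{sec:7}

By removing electrons with weights equal to an induced charge, we have proved the ionization conjecture for atoms and molecules with moving nuclei, including ground states at threshold. For clamped nuclei, the largest excess charge that a region of space can hold is comparable to the capacity of its unit neighborhood, as for a classical conductor with a bounded work function.

Several questions remain open. Our constants can be computed but are very large, so the proof says nothing about the expected bounds $N\le Z+1$ or $N\le Z+2$ for atoms. For moving nuclei we control the excess charge by $M$ and by the mean diameter, but not by the mean capacity. The obstacle is the irregular dependence of the set $\{h\ge1/2\}$ on the nuclear positions. Finally, we have not bounded the positive excess charge $Z-N$ of a stable molecule. That would require removing a nucleus together with its electrons.

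\appendix
\section{The Center of Mass}

Suppose that no nucleus is clamped, so that $\Psi$ depends on the relative coordinates only. Let $X$ be the center of mass, and take $g\in C_0^\infty(\R^3)$ with $\|g\|=1$. Put $\Psi_\lambda=\Psi\cdot\lambda^{-3/2}g(X/\lambda)$. This function is normalized, and $\|(H_N-E_N)\Psi_\lambda\|=O(\lambda^{-2})$. The numbers $E_N$ and $E_{N-1}$ are the same with and without the center of mass.

We repeat the proofs with $\Psi_\lambda$ in place of $\Psi$. The Schr\"odinger equation was used only in (\ref{ims}), whose left side now acquires the additional term $\operatorname{Re}(f^2\Psi_\lambda,(H_N-E_N)\Psi_\lambda)$. In Theorem~\ref{th:removal} the functions $f^2$ add up to $F\le CLN$. In Lemma~\ref{lem:crowd} they add up to at most $LN$. Therefore (\ref{partc}) and (\ref{final}) hold with an error that vanishes as $\lambda\to\infty$ at fixed $L$.

Both expectations in (\ref{final}) involve translation invariant functions, so they do not depend on $\lambda$. Letting first $\lambda\to\infty$ and then $L\to\infty$ proves Theorem~\ref{th:main}(a).

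For part (c) we need $\langle F\rangle$ to stay away from zero as $\lambda\to\infty$. Every active cell has $s\ge s_0=\varepsilon/(50(N+Z))$. Hence $1-u(x_1)\le CF/s_0$. The home cell of the first electron gives $u(x_1)\le CF/s_0^2$. Adding these inequalities, we find $F\ge cs_0^2$ for every configuration, and (c) follows from (\ref{partc}).

\end{document}
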